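\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{pg}[thm]{\!\!}

\def\FF{\mathbb{F}}
\def\AA{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\GG{\mathbb{G}}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\kb{\bar k}
\def\cO{\mathcal{O}}
\def\cK{\mathcal{K}}
\def\cH{\mathcal{H}}
\def\cV{\mathcal{V}}
\def\cT{\mathcal{T}}
\def\cN{\mathcal{N}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\title{Congruences in short boxes over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g\in\FF_q[t]$ be squarefree. We count the solutions of $x_1\dotsm x_r\equiv c\pmod g$ for which every $x_i$ lies in a prescribed interval. If $q$ is large in terms of $r$ and $\varepsilon$, we obtain an asymptotic formula for every unit $c$ and every box that contains at least $|g|^{1+\varepsilon}$ tuples of units. In particular, the modular hyperbola is equidistributed in all squares of side $|g|^{1/2+\varepsilon}$. The range is optimal up to $\varepsilon$.

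We also show that a nonsingular ternary form of degree less than the characteristic has a nonzero zero of size $O(|g|^{1/2+\varepsilon})$ modulo every polynomial $g$, again for large $q$. For quadratic forms, this is the function field version of a conjecture of Heath-Brown.

Both results follow from bounds on the locus where a family of varieties fails to be locally trivial. The first bound is proved with logarithmic forms, the second with rank $2$ bundles on the projective line.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\noindent
The solutions of a congruence are expected to be equidistributed in much smaller boxes than estimates for complete exponential sums can reach. The basic example is the modular hyperbola $xy\equiv c\pmod p$. Weil's bound for Kloosterman sums counts its points in a square of side $p^{3/4+\varepsilon}$, whereas the heuristic threshold is $p^{1/2+\varepsilon}$. Lowering the exponent $3/4$ is a long-standing problem; see Shparlinski's survey \cite{Shp}. For $x_1\dotsm x_r\equiv c$, the heuristic threshold is $p^{1/r+\varepsilon}$, while Burgess' estimate \cite{Bur} requires intervals longer than $p^{1/4}$, however large $r$ may be.

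A second example is the least zero of a ternary quadratic form modulo $N$. Schinzel, Schlickewei and Schmidt \cite{SSS} found a nonzero solution of size $O(N^{2/3})$. For odd squarefree $N$ prime to the determinant, Heath-Brown \cite{HB} obtained the exponent $5/8+\varepsilon$ and conjectured the exponent $1/2+\varepsilon$.

In this paper, we solve both problems for the ring $\FF_q[t]$, where $q$ is fixed and sufficiently large in terms of $\varepsilon$, and the degree of the modulus $g$ is arbitrary. Put $|g|=q^{\deg g}$.

The closest earlier results concern the first problem. Sawin \cite{Saw2} proved nearly square-root cancellation for factorisation functions in progressions to squarefree moduli. This covers the case in which each $x_i$ runs through the monic polynomials of a given degree. For intervals in arbitrary position, the count is no longer the sum of a factorisation function over a progression. Here Sawin and Shusterman obtained nearly square-root cancellation for short character sums \cite{SS1} and for short sums of trace functions \cite{SS2}, including a version of Hooley's Hypothesis $R^*$. When square-root cancellation is inserted term by term into the Fourier expansion of a box, it gives the exponent $2/3$ for the hyperbola. For the second problem, the Chevalley--Warning theorem gives the exponent $2/3$ over every finite field.

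Our first result is Theorem \ref{thm_products}. Let $g$ be squarefree of degree $m$, let $I_1,\dotsc,I_r$ be intervals modulo $g$ whose product has $q^{m+\rho}$ elements, where $\rho\geq0$, and let $I_i^\times$ be the set of units in $I_i$. For every unit $c$, the number $N(c)$ of solutions of $x_1\dotsm x_r\equiv c$ with $x_i\in I_i$ satisfies
$$ \Bigl|\,N(c)-\frac{\#I_1^\times\dotsm\#I_r^\times}{\varphi(g)}\,\Bigr| \ \leq\ 6\,(r+2)^{2m+\rho}\,q^{\rho/2+2^r}. $$
For large $q$, the error is close to the square root of the main term, and cubes of side $|g|^{1/r+\varepsilon}$ are covered.

Our second result is Theorem \ref{thm_ternary}, which counts the zeros of a nonsingular ternary form in cubes of side $|g|^{1/2+\varepsilon}$ about the origin. It implies the conjectured bound for the least zero, for all moduli and for forms of every degree $d\geq2$ below the characteristic (Corollary \ref{cor_ternary}). In both results, a given $q$ yields $\varepsilon$ of order $1/\log q$. We do not obtain every $\varepsilon$ for a single $q$, and we prove nothing about the integers.

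The overall strategy is to move the variety of solutions in a family and to bound the support of the vanishing cycles. It goes back to Katz' appendix to \cite{Hoo}, and it was adapted to $\FF_q[t]$ in \cite{Saw1}, \cite{Saw2} and \cite{SS1}. The new ingredients are two bounds for this support, Propositions \ref{prop_dim_products} and \ref{prop_dim_ternary}.

The text is arranged as follows. Section \ref{sec_def} fixes notation and lists the results that we quote. Section \ref{sec_families} shows that a mean square estimate over a family holds for each member if the family has a small critical set. In section \ref{sec_log}, we give a criterion for local acyclicity in terms of logarithmic forms. We apply it to a compactified box in section \ref{sec_box} and deduce the theorem on products in section \ref{sec_products}. In section \ref{sec_bundles}, we attach a rank $2$ bundle to each zero of a ternary form and bound the families along which this bundle has nonzero first cohomology. Section \ref{sec_ternary} contains the application to small zeros.

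\section{Definitions}\label{sec_def}

\noindent
This section introduces intervals as algebraic varieties and records the facts from \'etale cohomology on which the proofs rest.

\begin{pg}
Let $k=\FF_q$ have characteristic $p$ and algebraic closure $\kb$. Unless stated otherwise, $g\in k[t]$ is squarefree of degree $m\geq1$, with roots $a_1,\dotsc,a_m\in\kb$. Put $R=k[t]/(g)$ and $\varphi(g)=\#R^\times$. Evaluation at the roots identifies $R\otimes\kb$ with $\kb^m$. Let $T$ be the torus over $k$ with $T(k')=(R\otimes k')^\times$ for every extension $k'$ of $k$.

For $1\leq n\leq m$, let $V_n\subset R$ be the space of polynomials of degree less than $n$. An \emph{interval of length $n$} is a coset $I=b+V_n$ in $R$. It has $q^n$ elements, and we put $I^\times=I\cap R^\times$. We also regard $I$ as an affine space of dimension $n$ over $k$.
\end{pg}

\begin{pg}\label{facts}
Fix a prime $\ell\neq p$ and an isomorphism $\Ql\simeq\mathbb C$. For a variety $Y$, put $b(Y)=\sum_i\dim H^i_c(Y_{\kb},\Ql)$. Besides the trace formula and proper base change, we use the following results.
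\begin{enumerate}
\item\label{fact_weights} For a morphism $\pi$ of varieties over $k$, the sheaf $R^i\pi_!\Ql$ is mixed of weights at most $i$. The irreducible constituents of a lisse mixed sheaf are pure (\cite[3.3.1 and 3.4.1]{Del}).
\item\label{fact_betti} If $Y\subset\AA^N$ is defined by $m$ equations of degree at most $d$, then $b(Y)\leq3(d+2)^{N+m}$ (\cite[Thm.\ 12]{Kat}).
\item\label{fact_psi} Consider a scheme of finite type over a strictly henselian trait, and a constructible sheaf $\cK$ whose support in the generic fibre has dimension at most $\rho$. Then the nearby cycles satisfy $\dim\supp R^i\Psi\cK\leq\rho-i$ (\cite[4.4.2]{BBD}).
\item\label{fact_ula} A sheaf on $Z\times S$ that is pulled back from $Z$ is universally locally acyclic over $S$ (\cite[Th.\ finitude, 2.16]{SGA}). Universal local acyclicity is local in the \'etale topology, and it is preserved by smooth inverse images and proper direct images.
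\item\label{fact_char} If $\chi$ is a nontrivial character of $R^\times$ and $I$ is an interval of length $n$, then $\sum_{x\in I^\times}\chi(x)=O(q^{(n+1)/2})$, where the implied constant depends only on $m$ (\cite[Thm.\ 2.1]{SS1}).
\end{enumerate}
\end{pg}

\section{Counting points in families}\label{sec_families}

\noindent
The aim of this section is to pass from an estimate on average to an estimate for every fibre. The first lemma is Katz' vanishing cycle argument from \cite{Hoo}. Second moments over extension fields are used in a similar way by Hooley in the same paper.

\begin{pg}
Let $S$ be a smooth geometrically irreducible variety over $k$, let $Z$ be a projective variety over $k$, and let $U\subset Z\times S$ be locally closed. We write $\pi:U\to S$ for the projection and $U_s$ for its fibres. Let $\cK_U$ be the constant sheaf $\Ql$ on $U$, extended by zero to $Z\times S$.
\end{pg}

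\begin{df}
A closed subset $\Sigma$ of $(Z\times S)_{\kb}$ is a \emph{critical set} for $U$ if $\cK_U$ is universally locally acyclic over $S$ on the complement of $\Sigma$. For integers $\rho,\sigma\geq0$, we say that $U$ is \emph{of type $(\rho,\sigma)$} if there is a critical set $\Sigma$ such that $\dim U_s\leq\rho$ and $\dim\Sigma_s\leq\sigma$ for all $s\in S(\kb)$. By constructibility, these bounds then hold at all geometric points of $S$.
\end{df}

\begin{lemma}\label{lemma_lisse}
If $U$ is of type $(\rho,\sigma)$, then $R^i\pi_!\Ql$ is lisse for $i>\rho+\sigma+1$.
\end{lemma}

\begin{proof}
It suffices to show that the specialisation map is bijective along every strictly henselian trait over $S_{\kb}$. Let $s$ and $\eta$ be its closed and its geometric generic point, and let $\Phi$ be the complex of vanishing cycles of $\cK_U$ on $Z_s$. There is an exact sequence
$$ H^{i-1}(Z_s,\Phi)\longrightarrow H^i_c(U_s,\Ql)\longrightarrow H^i_c(U_\eta,\Ql)\longrightarrow H^i(Z_s,\Phi). $$
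The complex $\Phi$ is supported on $\Sigma_s$, and it is the cone of $\cK_U|_{Z_s}\to R\Psi\cK_U$. By \ref{facts}\,(\ref{fact_psi}), the support of $\cH^j(\Phi)$ therefore has dimension at most $\min\{\sigma,\rho-j\}$. Hence $H^a(Z_s,\cH^j(\Phi))$ vanishes for $a>\sigma+(\rho-j)$. It follows that $H^i(Z_s,\Phi)=0$ for $i>\rho+\sigma$.
\end{proof}

\begin{prop}\label{prop_family}
Let $U$ be of type $(\rho,\sigma)$, let $w\geq\rho+\sigma+1$, and suppose that $b(U_s)\leq B$ for all $s\in S(\kb)$. Assume that there are numbers $M_\nu$ such that
$$ \sum_{s\in S(\FF_{q^\nu})}\bigl|\,\#U_s(\FF_{q^\nu})-M_\nu\,\bigr|^2\ =\ O\bigl(q^{\nu(w+\dim S)}\bigr)\qquad\text{as }\nu\to\infty. $$
\begin{enumerate}
\item\label{fam1} There is a number $A$ such that $|\#U_s(k)-A|\leq Bq^{w/2}$ for all $s\in S(k)$.
\item\label{fam2} If the sequence $M_\nu$ is a sum of at most $B'$ sequences of the form $\pm\alpha^\nu$, then $|\#U_s(k)-M_1|\leq(B+B')q^{w/2}$ for all $s\in S(k)$.
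\end{enumerate}
\end{prop}

\begin{proof}
By \ref{facts}\,(\ref{fact_weights}), weights greater than $w$ occur only in the sheaves $R^i\pi_!\Ql$ with $i>w$. These are lisse by Lemma \ref{lemma_lisse}. For $s\in S(\FF_{q^\nu})$, let $A_\nu(s)$ be the contribution of their irreducible constituents of weight greater than $w$ to the trace formula. Then
\begin{equation}\label{eq_high}
\bigl|\,\#U_s(\FF_{q^\nu})-A_\nu(s)\,\bigr|\ \leq\ Bq^{\nu w/2}.
\end{equation}

An irreducible lisse sheaf is either geometrically irreducible, or Frobenius permutes its geometric isotypic components in a cycle of some length $l>1$. In the latter case, its traces vanish unless $l$ divides $\nu$. Let $e$ be a common multiple of the lengths that occur, and assume from now on that $\nu\equiv1\pmod e$. Two geometrically irreducible sheaves that are geometrically isomorphic differ by a constant twist. Thus
$$ A_\nu(s)\ =\ \sum_{j=0}^{h}c_j(\nu)\,\tau_j(s). $$
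Here the $\tau_j$ are the trace functions of geometrically irreducible and geometrically non-isomorphic lisse sheaves $\cV_j$ of weight $0$, with $\cV_0=\Ql$. Each $c_j(\nu)$ is a finite sum of terms $\pm\beta^\nu$ with $|\beta|>q^{w/2}$.

Deligne's theorem \cite[3.3.1]{Del}, applied to $\cV_i\otimes\cV_j^\vee$, shows that the matrix with entries $q^{-\nu\dim S}\sum_s\tau_i(s)\overline{\tau_j(s)}$ tends to the identity. Together with \eqref{eq_high}, the hypothesis therefore gives
$$ c_0(\nu)-M_\nu=O(q^{\nu w/2})\qquad\text{and}\qquad c_j(\nu)=O(q^{\nu w/2})\quad\text{for }j\geq1. $$

Let $c(\nu)$ be any finite sum of terms $\pm\beta^\nu$ with $|\beta|>q^{w/2}$, and suppose that $c(\nu)=O(q^{\nu w/2})$. The rational function $\sum_{i\geq0}c(1+ei)z^i$ vanishes at infinity. Its possible poles $\beta^{-e}$ lie in the disc $|z|<q^{-ew/2}$, on which the series converges. So the function is zero, and $c(1)=0$.

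This shows that $c_j(1)=0$ for $j\geq1$, and (\ref{fam1}) holds with $A=c_0(1)$. In the situation of (\ref{fam2}), let $M_\nu^+$ be the sum of those terms of $M_\nu$ for which $|\alpha|>q^{w/2}$. The same argument, applied to $c_0(\nu)-M_\nu^+$, gives $A=M_1^+$. Finally, $|M_1-M_1^+|\leq B'q^{w/2}$.
\end{proof}

\begin{rem}
The implied constant in the hypothesis does not appear in the conclusion. It may therefore depend on the modulus $g$ in any way.
\end{rem}

\section{Logarithmic forms and local acyclicity}\label{sec_log}

\noindent
In this section, we construct a critical set for the graph of a map to a torus. We work over $\kb$.

\begin{pg}
Let $X$ be a smooth variety of dimension $N$, let $D\subset X$ be a divisor with simple normal crossings, and put $X^\circ=X-D$. Let $f=(f_1,\dotsc,f_m):X^\circ\to T$ be a morphism with graph $\Gamma\subset X\times T$. The forms $\dlog f_j$ are global sections of the vector bundle $\Omega^1_X(\log D)$. We call $z\in X$ \emph{degenerate} if their values in the fibre at $z$ are linearly dependent. The degenerate points form a closed subset $X^{\rm deg}$.
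\end{pg}

\begin{lemma}\label{lemma_log}
The sheaf $\cK_\Gamma$ is universally locally acyclic over $T$ outside the set $\overline\Gamma\cap(X^{\rm deg}\times T)$, where $\overline\Gamma$ is the closure of $\Gamma$ in $X\times T$.
\end{lemma}

\begin{proof}
The sheaf vanishes outside $\overline\Gamma$. So consider a closed point $(z,c)$ for which $z$ is not degenerate. After shrinking $X$ around $z$, there is an \'etale map $s=(s_1,\dotsc,s_N):X\to\AA^N$ such that $D$ is defined by $s_1\dotsm s_N=0$. Some of the $s_i$ may be units. We may also assume that $f_j=u_j\prod_is_i^{e_{ij}}$ with units $u_j$ on $X$.

The torus $G=(\GG_{\rm m})^N$ acts on $\AA^N$. Put
$$ W\ =\ \{\,(z',\gamma,z'')\in X\times G\times X\mid s(z'')=\gamma\, s(z')\,\}. $$
The map $(z',\gamma)$ from $W$ to $X\times G$ is \'etale. Define $h:W\to T$ by
$$ h_j\ =\ \frac{u_j(z'')}{u_j(z')}\prod_i\gamma_i^{e_{ij}}. $$
On $W$, the point $z'$ lies in $X^\circ$ if and only if $z''$ does, and then $f(z'')=h\cdot f(z')$.

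The tangent space of $W$ at $o=(z,1,z)$ is the direct sum of the tangent spaces of $X$ and $G$. The differential of $h$ vanishes on the first summand. On the second, its matrix has the entries $e_{ij}+(s_iu_j^{-1}\partial u_j/\partial s_i)(z)$. These are the coefficients of the forms $\dlog f_j$ with respect to the basis $\dlog s_i$, so the matrix has rank $m$.

Choose a smooth subvariety $G'\subset G$ of dimension $m$ through $1$ on whose tangent space the differential of $h$ is bijective, and let $W'\subset W$ be its inverse image. The two maps
$$ \alpha=(z',c\,h)\qquad\text{and}\qquad\beta=(z'',c\,h) $$
from $W'$ to $X\times T$ are \'etale at $o$. They send $o$ to $(z,c)$ and have the same composition with the projection to $T$. Moreover,
$$ \beta^{-1}(\Gamma)\ =\ \alpha^{-1}\bigl(f^{-1}(c)\times T\bigr). $$
Thus $\cK_\Gamma$ is isomorphic to a sheaf pulled back from $X$, \'etale locally at $(z,c)$ and compatibly with the maps to $T$. The lemma follows from \ref{facts}\,(\ref{fact_ula}).
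\end{proof}

\section{Compactification of a box}\label{sec_box}

\noindent
We now consider the multiplication map on a product of intervals. We show that it has a critical set whose fibres have dimension bounded in terms of the number of factors alone.

\begin{pg}\label{special}
Let $I=b+V_n$ be an interval, and let $\bar I\simeq\PP^n$ be its projective closure, with hyperplane $H_\infty=\PP(V_n)$ at infinity. Over $\kb$, let $H_j\subset\bar I$ be the closure of the hyperplane $x(a_j)=0$. For $z\in I(\kb)$, put
$$ J(z)\ =\ \{\,j\mid z(a_j)=0\,\}. $$
We call $z$ \emph{special} if $\#J(z)>n$. No point of $H_\infty$ is called special.

Any $n$ of the evaluation maps at $a_1,\dotsc,a_m$ are linearly independent on $V_n$. A special point is thus determined by $n$ of its zeros, so there are only finitely many special points. This finiteness also underlies \cite[Thm.\ 2.1]{SS1}. Let $\tilde I\to\bar I$ be the blow-up of the special points, and let $\tilde H_j$ be the strict transform of $H_j$. If $n=1$, we regard a special point as its own exceptional divisor, and $\tilde H_j$ is empty if $H_j$ is special.
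\end{pg}

\begin{lemma}\label{lemma_snc}
The complement of $I\cap T$ in $\tilde I$ is a divisor with simple normal crossings. If $\tilde H_j$ is not empty, then the function $x(a_j)$ vanishes to order one along $\tilde H_j$, and the functions $x(a_l)$ with $l\neq j$ have order zero along it.
\end{lemma}

\begin{proof}
A point of $I$ that is not special lies on at most $n$ of the $H_j$, and these meet transversally. A nonzero polynomial in $V_n$ has at most $n-1$ roots. Hence the hyperplanes $\xi(a_j)=0$ have normal crossings in $\PP(V_n)$. They are the intersections of the $H_j$ with $H_\infty$. For $j\in J(z)$, they are also the intersections of the $\tilde H_j$ with the exceptional divisor $\PP(V_n)$ over a special point $z$. This proves the first claim. The second holds since the $H_j$ are pairwise distinct unless $n=1$, in which case they coincide only at special points.
\end{proof}

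\begin{pg}\label{arcs}
Let $x$ be a point of $I\cap T$ with values in $\kb((u))$, and let $v$ be the valuation of this field. Let $\tilde z\in\tilde I$ and $z\in\bar I$ be the limits of $x$. We define integers $\mu_1,\dotsc,\mu_m$ as follows, where $\xi$ denotes a nonzero element of $V_n\otimes\kb$ and $\kappa$ a positive integer.
\begin{enumerate}
\item If $z$ lies in $I$ and is not special, put $\mu_j=0$ for all $j$.
\item If $z\in H_\infty$, then $x=b+u^{-\kappa}(\xi+O(u))$. Put $\mu_j=-\kappa$ for all $j$.
\item If $z$ is special, then $x=z+u^{\kappa}(\xi+O(u))$. Put $\mu_j=\kappa$ for $j\in J(z)$, and $\mu_j=0$ otherwise.
\end{enumerate}
In each case, we read off that
\begin{equation}\label{eq_val}
v\bigl(x(a_j)\bigr)\ \geq\ \mu_j,\qquad\text{with equality if and only if }\tilde z\notin\tilde H_j.
\end{equation}
\end{pg}

\begin{pg}\label{setup_box}
Let $r\geq2$, and let $I_1,\dotsc,I_r$ be intervals of lengths $n_1,\dotsc,n_r$. We write $H_{ij}$ and $\tilde H_{ij}$ for the divisors that belong to $I_i$. Put
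$$ Z=\prod_i\bar I_i,\qquad X=\prod_i\tilde I_i,\qquad X^\circ=\prod_i(I_i\cap T), $$
and let $f:X^\circ\to T$ be the multiplication map. Its graph is a subvariety $\Gamma$ of $X\times T$, and also a subvariety $U$ of $Z\times T$. The latter is defined over $k$.

Let $\Sigma\subset(Z\times T)_{\kb}$ be the image of $\overline\Gamma\cap(X^{\rm deg}\times T)$. The map $X\times T\to Z\times T$ is proper and induces an isomorphism $\Gamma\to U$. So $\Sigma$ is closed, and $\cK_U$ is the derived direct image of $\cK_\Gamma$. By Lemmas \ref{lemma_log} and \ref{lemma_snc} and by \ref{facts}\,(\ref{fact_ula}), $\Sigma$ is a critical set for $U$.

For $z=(z_1,\dotsc,z_r)\in Z(\kb)$, let $\Lambda(z)$ be the set of all $i$ for which $z_i$ is special. The sets $J(z_i)$ with $i\in\Lambda(z)$ generate a partition of $\{1,\dotsc,m\}$ into at most $2^{\#\Lambda(z)}$ nonempty parts. We call them the \emph{blocks of $z$}.
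\end{pg}

\begin{lemma}\label{lemma_block}
Let $(z,c)\in\Sigma(\kb)$. Then $z$ has a block $J$ such that $z_i\notin H_{ij}$ for all $j\in J$ and all $i\notin\Lambda(z)$.
\end{lemma}

\begin{proof}
Choose a degenerate point $\tilde z=(\tilde z_1,\dotsc,\tilde z_r)$ over $z$ with $(\tilde z,c)\in\overline\Gamma$. There is a nonzero vector $\lambda\in\kb^m$ such that
$$ \sum_j\lambda_j\dlog f_j\ =\ \sum_{i,j}\lambda_j\dlog x_i(a_j) $$
vanishes at $\tilde z$ as a logarithmic form. Its residue along every boundary divisor through $\tilde z$ then vanishes at $\tilde z$. By Lemma \ref{lemma_snc}, the residue along the divisor $\tilde H_{ij}$ of the $i$-th factor is the constant $\lambda_j$. Choose $l$ with $\lambda_l\neq0$. It follows that $\tilde z_i\notin\tilde H_{il}$ for all $i$.

The point $(\tilde z,c)$ is the limit of a $\kb((u))$-valued point $(x,f(x))$ of $\Gamma$. Since $c$ lies in $T$, we have $\sum_iv(x_i(a_j))=0$ for every $j$. Let $\mu_{ij}$ be the integers attached to $x_i$ in paragraph \ref{arcs}. By \eqref{eq_val},
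$$ \sum_i\mu_{ij}\ \leq\ 0,\qquad\text{with equality if and only if }\tilde z_i\notin\tilde H_{ij}\text{ for all }i. $$
Equality holds for $j=l$. By the definition of the $\mu_{ij}$, the sum on the left depends only on the block that contains $j$. So equality holds on the whole block $J$ of $l$. For $i\notin\Lambda(z)$, the blow-up is an isomorphism near $z_i$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop_dim_products}
For every $c\in T(\kb)$, we have $\dim\Sigma_c\leq2^{r-1}$.
\end{prop}

\begin{proof}
Let $Y$ be an irreducible closed subset of $\Sigma_c$. Suppose that for some $i$, the image $\pr_i(Y)\subset\bar I_i$ has positive dimension and contains a special point. Choose a hyperplane in $\bar I_i$ that contains no special point. It meets $\pr_i(Y)$, so its inverse image in $Y$ has an irreducible component of dimension $\dim Y-1$. On this component, the $i$-th coordinate is never special. We replace $Y$ by the component and repeat the step as long as possible. No index is used twice.

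We arrive at an irreducible closed subset $Y'$ on which each coordinate is either never special or equal to a fixed special point. Let $\Lambda$ be the set of indices of the second kind. We have made at most $r-\#\Lambda$ steps. If $\#\Lambda=r$, then $Y=Y'$ is a point. Assume that $\#\Lambda<r$.

All points of $Y'$ have the same blocks. Choose one index $j$ in each block. For each chosen $j$, the sum of the inverse images of the $H_{ij}$ with $i\notin\Lambda$ is an ample divisor on $\prod_{i\notin\Lambda}\bar I_i$. The variety $Y'$ embeds into this product. By Lemma \ref{lemma_block}, it misses the intersection of these divisors, of which there are at most $2^{\#\Lambda}$. Hence $\dim Y'\leq2^{\#\Lambda}-1$, and
\[ \dim Y\ \leq\ r-\#\Lambda+2^{\#\Lambda}-1\ \leq\ 2^{r-1}. \qedhere \]
\end{proof}

\begin{rem}
The two compactifications have different purposes. Local acyclicity is proved on $X$, where the boundary has normal crossings. The dimension is measured on $Z$, where the exceptional divisors are contracted. In this way, we need no bound for the part of the degenerate locus that moves inside the exceptional divisors.
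\end{rem}

\section{Application to products of intervals}\label{sec_products}

\noindent
We combine the last three sections to count the solutions of $x_1\dotsm x_r=c$ in a box.

\begin{pg}
With the notation of paragraph \ref{setup_box}, put $\rho=\max\{0,\,n_1+\dotsb+n_r-m\}$. For $c\in R^\times$, let
$$ N(c)\ =\ \#\{\,(x_1,\dotsc,x_r)\in I_1\times\dotsb\times I_r\mid x_1\dotsm x_r=c\,\}. $$
The mean value of $N(c)$ over $R^\times$ is $M=\#I_1^\times\dotsm\#I_r^\times/\varphi(g)$.
\end{pg}

\begin{thm}\label{thm_products}
Let $q$ be a prime power, let $g\in\FF_q[t]$ be squarefree of degree $m\geq1$, and let $r\geq2$. For all intervals $I_1,\dotsc,I_r$ and all $c\in R^\times$,
$$ |N(c)-M|\ \leq\ 6\,(r+2)^{2m+\rho}\,q^{\rho/2+2^r}. $$
\end{thm}

\begin{proof}
Put $\sigma=2^{r-1}$. Outside $\Sigma_c$, the map $f$ is smooth along $U_c$, so this part of $U_c$ has dimension at most $\rho$. By Proposition \ref{prop_dim_products}, the family $U$ is thus of type $(\rho+\sigma,\sigma)$. Put $w=\rho+2^r+1$.

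The fibre $U_c$ is defined by $m$ equations of degree $r$ in an affine space of dimension at most $m+\rho$. By \ref{facts}\,(\ref{fact_betti}), we may take $B=3(r+2)^{2m+\rho}$.

Parseval's identity on $R^\times$ and \ref{facts}\,(\ref{fact_char}) give
$$ \sum_{c\in R^\times}|N(c)-M|^2\ =\ \frac1{\varphi(g)}\sum_{\chi\neq1}\ \prod_{i=1}^r\ \Bigl|\sum_{x\in I_i^\times}\chi(x)\Bigr|^2\ =\ O(q^{m+\rho+r}), $$
where the constant depends only on $m$ and $r$. Since $g$ stays squarefree over $\FF_{q^\nu}$, the same estimate holds over that field, with $q^\nu$ in place of $q$. As $\dim T=m$ and $\rho+r\leq w$, Proposition \ref{prop_family} applies.

We obtain a number $A$ with $|N(c)-A|\leq Bq^{w/2}$ for all $c\in R^\times$. Averaging over $c$ gives $|M-A|\leq Bq^{w/2}$. The theorem follows since $w/2\leq\rho/2+2^r$.
\end{proof}

\begin{cor}\label{cor_products}
Let $\varepsilon>0$ and $q^{\varepsilon/4}\geq3^r(r+2)^{r+1}$. If $\#I_1^\times\dotsm\#I_r^\times\geq|g|^{1+\varepsilon}$, then
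$$ \Bigl|\,\frac{N(c)}{M}-1\,\Bigr|\ \leq\ 6\,q^{2^r}\,|g|^{-\varepsilon/4}\qquad\text{for all }c\in R^\times. $$
In particular, if $\deg g$ is large in terms of $r$ and $\varepsilon$, then every unit modulo $g$ is a product $x_1\dotsm x_r$ with $x_i\in I_i$.
\end{cor}

\begin{proof}
Let $I$ be an interval of length $n$ that contains a unit. For a divisor $h$ of $g$, the number of multiples of $h$ in $I$ differs from $q^{n-\deg h}$ by at most $1$. There are at most $2^m$ monic divisors, and $\varphi(g)\geq2^{-m}|g|$. By inclusion and exclusion,
$$ \#I^\times\ \geq\ \max\{1,\ 2^{-m}q^n-2^m\}\ \geq\ 8^{-m}q^n. $$

The hypothesis implies that $\rho=\sum n_i-m$, so $M\geq8^{-rm}q^\rho$. Furthermore, $2m+\rho\leq(r+1)m$. The error in Theorem \ref{thm_products} is therefore at most
$$ 6\,q^{2^r}\bigl(3^r(r+2)^{r+1}\bigr)^mM^{1/2}\ \leq\ 6\,q^{2^r}|g|^{\varepsilon/4}M^{1/2}. $$
It remains to divide by $M$ and to use that $M\geq|g|^\varepsilon$.
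\end{proof}

\begin{rem}
If $\#I_1^\times\dotsm\#I_r^\times<\varphi(g)$, then some unit is not a product at all. So the exponent $1+\varepsilon$ cannot be replaced by a number less than $1$.
\end{rem}

\begin{eg}[The modular hyperbola]
Let $r=2$, let $g$ be irreducible, and let $q>16$. If $n_1+n_2\geq m$, then $M\geq q^\rho/4$. Theorem \ref{thm_products} shows that $N(c)>0$ whenever $(q/16)^{\rho/2}>24\,q^4\,16^m$. Thus for every
$$ \theta\ >\ \frac12+\frac{4}{\log_2q-4} $$
and all sufficiently large $m$, each square of side at least $|g|^\theta$ meets each hyperbola $xy=c$ with $c\neq0$.
\end{eg}

\section{Rank $2$ bundles attached to ternary forms}\label{sec_bundles}

\noindent
We turn to the second problem. A primitive zero of a ternary form modulo $g$ is a map $\PP^1\to\PP^2$ that sends each root of $g$ to a prescribed plane curve. In this section, we study the deformations of such maps. We work over $\kb$.

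\begin{pg}\label{setup_forms}
Let $2\leq d<p$. Let $F$ be a ternary form of degree $d$ with coefficients in $R$, and let $F_j$ be its specialisation at $a_j$. We assume that $F$ is \emph{nonsingular modulo $g$}, which means that every $F_j$ defines a smooth curve $C_j\subset\PP^2$. Since $p>d$, each $C_j$ has only finitely many flexes (\cite[Cor.\ 1.8]{SV}).

Fix an integer $e\geq0$ and a subset $J\subset\{1,\dotsc,m\}$. Let $y$ be a triple of binary forms of degree $e$ without a common zero, such that $F_j(y(a_j))=0$ for all $j\notin J$. Let $\cT_y\subset\cO_{\PP^1}(e)^3$ be the sheaf of sections $\delta$ that satisfy
$$ \nabla F_j(y(a_j))\cdot\delta(a_j)=0\qquad\text{for all }j\notin J. $$
By Euler's identity, $\cT_y$ contains the line subbundle $\cO\cdot y$. The quotient $\cN_y=\cT_y/\cO\cdot y$ is a rank $2$ bundle. It arises from the inverse image of the tangent bundle of $\PP^2$ by one elementary modification at each $a_j$ with $j\notin J$.

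We call $y$ \emph{obstructed} if $H^1(\PP^1,\cN_y)\neq0$. By semicontinuity, the obstructed triples up to scalars form a quasi-projective variety $Y(e,J)$.
\end{pg}

\begin{lemma}\label{lemma_obstructed}
We have $\dim Y(e,J)\leq\max\{\,e+1,\ 2e-m+\#J+1\,\}$.
\end{lemma}

\begin{proof}
Let $K$ be the function field of a reduced irreducible component of dimension $s\geq1$. Let $y$ be its generic point, scaled so that one coefficient is $1$. The $\kb$-derivations of $K$ form a $K$-vector space of dimension $s$, and we let them act on the coefficients of forms.

Differentiating $F_j(y(a_j))=0$ shows that $\partial y$ is a section of $\cT_y$ for every derivation $\partial$. If its image in $\cN_y$ is zero, then $\partial y$ is a scalar multiple of $y$. The scaling forces $\partial y=0$ and hence $\partial=0$.

Since $y$ is obstructed, $\cN_y$ has a direct summand of negative degree. All its global sections therefore lie in one line subbundle. Consequently there is a triple $z$ of binary forms over $K$, of some degree $e'$ and without a common zero, such that
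$$ z\cdot y=0\qquad\text{and}\qquad z\cdot\partial y=0\quad\text{for all }\partial. $$
It follows that also $\partial z\cdot y=0$. Taking cross products, we obtain
$$ y\times\partial y=h_\partial\,z\qquad\text{and}\qquad z\times\partial z=h^*_\partial\,y $$
with binary forms $h_\partial$ of degree $2e-e'$ and $h^*_\partial$ of degree $2e'-e$. Both depend $K$-linearly on $\partial$, and the map $\partial\mapsto h_\partial$ is injective. Thus
\begin{equation}\label{eq_first}
s\ \leq\ 2e-e'+1.
\end{equation}

Let $\partial'$ be a second derivation. We expand $(z\times\partial z)\times\partial'y$ in two ways, and we apply $\partial$ to $z\cdot\partial'y=0$. This gives
\begin{equation}\label{eq_second}
h^*_\partial\,h_{\partial'}\ =\ -\,\partial z\cdot\partial'y\ =\ z\cdot\partial\partial'y.
\end{equation}
The commutator of $\partial$ and $\partial'$ is a derivation, so the right hand side is symmetric in $\partial$ and $\partial'$. Therefore $h^*_\partial h_{\partial'}=h^*_{\partial'}h_\partial$, and the map $\partial\mapsto h^*_\partial$ is either injective or zero.

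If it is injective, then $s\leq2e'-e+1$. Adding twice the inequality \eqref{eq_first} gives $s\leq e+1$.

Assume that it is zero. We claim that $h_\partial(a_j)=0$ for all $\partial$ and all $j\notin J$. Suppose otherwise, and put $P=y(a_j)$. Then $P$ and $\partial P$ are linearly independent. Both are orthogonal to the nonzero vectors $z(a_j)$ and $\nabla F_j(P)$, so these two vectors are proportional. By \eqref{eq_second}, we have $\nabla F_j(P)\cdot\partial^2P=0$. Differentiating $F_j(P)=0$ twice now shows that the Hessian form of $F_j$ at $P$ vanishes on $\partial P$. As $p\neq2$, the point $P$ is a flex of $C_j$. The flexes are finite in number and hence defined over $\kb$. But then $\partial P$ is proportional to $P$, which is a contradiction.

So all forms $h_\partial$ vanish at the same $m-\#J$ points. They have degree at most $2e$, which gives $s\leq2e-m+\#J+1$.
\end{proof}

\begin{pg}\label{transverse}
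Let $1\leq n\leq m$ and $W=V_n^3$. Let $S$ be the affine space over $k$ of all linear maps $\gamma:W\to R^3$. Over $\kb$, such a map has components $\gamma_j:W\to\kb^3$. Let
$$ U\ =\ \{\,([x],\gamma)\in\PP(W)\times S\mid F(\gamma x)=0\,\}. $$
For a point $([x],\gamma)$ of $U$, put $J=\{j\mid\gamma_jx=0\}$. We call the point \emph{transverse} if the linear map
\begin{equation}\label{eq_transverse}
W\longrightarrow\bigoplus_{j\in J}\kb^3\oplus\bigoplus_{j\notin J}\kb,\qquad\delta\longmapsto\Bigl((\gamma_j\delta)_{j\in J},\ \bigl(\nabla F_j(\gamma_jx)\cdot\gamma_j\delta\bigr)_{j\notin J}\Bigr)
\end{equation}
is surjective. This is an open condition on $U$. Indeed, $J$ can only shrink in a neighbourhood, and $\nabla F_j$ does not vanish at the nonzero zeros of $F_j$.

Let $\Sigma\subset U_{\kb}$ be the closed set of points that are not transverse. Let $\iota\in S(k)$ be the inclusion of $W$ into $R^3$.
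\end{pg}

\begin{prop}\label{prop_dim_ternary}
The set $\Sigma$ is a critical set for $U$. For every $\gamma\in S(\kb)$, the variety $U_\gamma-\Sigma_\gamma$ is empty or of dimension $3n-1-m$. Moreover, $\dim\Sigma_\iota\leq n$.
\end{prop}

\begin{proof}
Let $([x],\gamma)$ be transverse. The vector $x$ lies in the kernel of \eqref{eq_transverse}, so this map stays surjective on a hyperplane that does not contain $x$. Use the parallel hyperplane through $x$ as a chart of $\PP(W)$. Then the morphism
$$ (x',\gamma')\ \longmapsto\ \Bigl((\gamma'_jx')_{j\in J},\ \bigl(F_j(\gamma'_jx')\bigr)_{j\notin J},\ \gamma'\Bigr) $$
to $\AA^{3\#J}\times\AA^{m-\#J}\times S$ is smooth at $(x,\gamma)$. Under this morphism, $U$ is the inverse image of $\prod_{j\in J}\{F_j=0\}\times\{0\}\times S$, which has codimension $m$. In view of \ref{facts}\,(\ref{fact_ula}), this proves the first two claims.

Now let $[x]\in\Sigma_\iota$. Regard $x$ as a triple of binary forms of degree $n-1$, and write $x=h\,y$, where $y$ has degree $e$ and no common zero. The set $J$ consists of those $j$ for which $h(a_j)=0$. Put $l=n-1-e-\#J$, which is non-negative.

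The map \eqref{eq_transverse} is induced by a surjective map of sheaves whose source is $\cO(n-1)^3$ and whose kernel is isomorphic to $\cT_y(l)$. Since it is not surjective on global sections, $H^1(\cT_y(l))\neq0$. As $l\geq0$, it follows that $H^1(\cN_y(l))\neq0$, and then that $H^1(\cN_y)\neq0$. So $y$ lies in $Y(e,J)$.

There are finitely many pairs $(e,J)$. For each of them, $h$ varies up to scalars in a space of dimension $l$. By Lemma \ref{lemma_obstructed}, the corresponding part of $\Sigma_\iota$ has dimension at most
$$ l+\max\{e+1,\ 2e-m+\#J+1\}\ =\ \max\{n-\#J,\ n+e-m\}. $$
This is at most $n$ because $e<m$.
\end{proof}

\section{Application to small zeros}\label{sec_ternary}

\noindent
In this last section, we count the small zeros of a ternary form and derive the bound for the least zero.

\begin{thm}\label{thm_ternary}
Let $g\in\FF_q[t]$ be squarefree of degree $m$. Let $F$ be a ternary form of degree $d$, with $2\leq d<p$, that is nonsingular modulo $g$. Let $\delta_F$ be the proportion of zeros of $F$ in $R^3$. If $m/2<n\leq m$, then
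$$ \Bigl|\,\#\{x\in V_n^3\mid F(x)=0\text{ in }R\}-\delta_F\,q^{3n}\,\Bigr|\ \leq\ 10\,m\,(d+2)^{4m}\,q^{2n-m/2+1}. $$
\end{thm}

\begin{proof}
We use the notation of paragraph \ref{transverse}. Let $S^\circ\subset S$ be the set of all $\gamma$ with $\dim\Sigma_\gamma\leq n$. It is open because $\Sigma$ is proper over $S$, and it is Galois stable, hence defined over $k$. By Proposition \ref{prop_dim_ternary}, it contains $\iota$. Put $\rho=3n-1-m$. Since $\rho\geq n$, the restriction of $U$ to $S^\circ$ is of type $(\rho,n)$. Put $w=\rho+n+1=4n-m$.

We decompose $\PP(W)$ into affine cells and apply \ref{facts}\,(\ref{fact_betti}) to each of them. This gives $b(U_\gamma)\leq(d+2)^{3n+m}$, so we may take $B=(d+2)^{4m}$.

Let $C$ be the affine variety $F=0$ in $R^3$, which has dimension $2m$, and write $Q=q^\nu$. Choose $\gamma$ uniformly at random in $S(\FF_Q)$. For distinct points $[x]$ and $[x']$ of $\PP(W)(\FF_Q)$, the vectors $\gamma x$ and $\gamma x'$ are independent and uniformly distributed. So $\#U_\gamma(\FF_Q)$ has the mean value
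$$ M_\nu\ =\ \#\PP(W)(\FF_Q)\cdot\#C(\FF_Q)\cdot Q^{-3m}, $$
and its variance is at most $M_\nu=O(Q^\rho)$. This implies the hypothesis of Proposition \ref{prop_family} for $S^\circ$.

By the trace formula and \ref{facts}\,(\ref{fact_betti}), the sequence $M_\nu$ is a sum of at most $3n\cdot b(C)\leq9m(d+2)^{4m}$ sequences $\pm\alpha^\nu$. Part (\ref{fam2}) of Proposition \ref{prop_family} yields
$$ |\,\#U_\iota(k)-M_1\,|\ \leq\ 10\,m\,(d+2)^{4m}\,q^{2n-m/2}. $$
The number of zeros in $V_n^3$ is $1+(q-1)\,\#U_\iota(k)$, and $(q-1)M_1=\delta_F(q^{3n}-1)$. The theorem follows.
\end{proof}

\begin{cor}\label{cor_ternary}
Let $2\leq d<p$ and $0<\varepsilon\leq1/2$, and assume that $q^\varepsilon\geq4(d+2)^4$. Let $g\in\FF_q[t]$ be any nonzero polynomial. Let $F$ be a ternary form of degree $d$ over $\FF_q[t]$ that is nonsingular modulo every prime divisor of $g$. Then there is a nonzero $x\in\FF_q[t]^3$ with
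$$ F(x)\equiv0\pmod g\qquad\text{and}\qquad\max_i\deg x_i\ \leq\ \bigl(\tfrac12+\varepsilon\bigr)\deg g+2. $$
\end{cor}

\begin{proof}
Write $g=g_0g_1^2$ with $g_0$ squarefree. If $x$ is a solution for $g_0$, then $g_1x$ is a solution for $g$. So we may assume that $g$ is squarefree of degree $m$. Put $n=\lceil(1/2+\varepsilon)m\rceil+2$. It suffices to find a nonzero solution of degree less than $n$. If $n>m$, we take $x=(g,0,0)$. Assume that $n\leq m$.

Let a prime divisor of $g$ have residue field $\FF_Q$. The hypothesis implies $Q\geq4d^4$. By Weil's bound, the smooth plane curve $F=0$ has at least $(Q+1)/2$ points over $\FF_Q$, so $F$ has at least $Q^2/2$ zeros in $\FF_Q^3$. Hence $\delta_F\geq(2q)^{-m}$, and in particular $\delta_Fq^{3n}>2$. The ratio of the error term to the main term in Theorem \ref{thm_ternary} is at most
$$ 10\,m\,2^m(d+2)^{4m}\,q^{m/2-n+1}\ \leq\ 10\,\bigl(4(d+2)^4q^{-\varepsilon}\bigr)^m\,q^{-1}\ \leq\ \tfrac12. $$
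So $V_n^3$ contains more than one zero.
\end{proof}

\begin{eg}[An anisotropic form]
Let $q$ be odd, and let $a\in\FF_q$ be a non-square. The form $F=x_1^2-a\,x_2^2-t\,x_3^2$ is nonsingular modulo every prime other than $t$. It has no nontrivial zero over $\FF_q[t]$, because $x_1^2-a\,x_2^2$ is nonzero and of even degree whenever $(x_1,x_2)\neq0$. Every nonzero solution of $F(x)\equiv0\pmod g$ therefore satisfies $2\max_i\deg x_i+1\geq\deg g$. Thus the constant $1/2$ in Corollary \ref{cor_ternary} is optimal for quadratic forms. We make no claim of optimality for $d\geq3$.
\end{eg}

\end{document}
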